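\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{Manifolds of nonpositive curvature and of finite volume:\\
finiteness without analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complete smooth Riemannian manifold of finite volume, with
sectional curvature in $[-1,0]$ and negative Ricci curvature, is the interior
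of a compact manifold with boundary, and that the sum of its Betti numbers is
at most a dimensional constant times its volume. This removes real analyticity
from the finiteness theorem of Ballmann, Gromov and Schroeder.

Without the assumption on the Ricci curvature, we show that local Euclidean
factors along short closed geodesics are the only obstruction. For closed
manifolds we also bound the number of cells of a dominating complex.
\end{abstract}

\section{Introduction}

A manifold of bounded geometry has a uniformly locally finite atlas of normal
charts of a fixed size. For manifolds with boundary, such an atlas is
constructed by Schick \cite[3.2]{Schick}. The number of charts is proportional
to the volume, and this is why volume controls topology in bounded geometry.

Often it is only the universal covering which has bounded geometry. The volume
then still bounds the $L^2$-Betti numbers, by Cheeger and Gromov \cite{CG}.
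The ordinary topology is much harder to control, because it can hide in
collapsed regions of almost no volume. The basic case is that of a complete
$n$-manifold $M$ of finite volume with $-1\le\sec\le0$. There are two
questions. Is $M$ the interior of a compact manifold with boundary? And is
$\sum_i b_i(M)\le C(n)\vol(M)$?

Gromov \cite{G78} showed that both answers are positive if $\sec<0$, and his
graph manifolds show that both are negative in general. The finiteness theorem
of Ballmann, Gromov and Schroeder \cite{BGS} gives positive answers if the
metric is \emph{real analytic} and the universal covering has no Euclidean
factor. The conjecture that negative Ricci curvature can take the place of
analyticity is, as far as I know, due to Gromov and goes back to \cite{BGS}.
The later work known to me assumes analyticity, local symmetry or negative
sectional curvature when there is collapse
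\cite{Samet,Gelander,BaGS,ABBG}. For smooth metrics, Cao, Cheeger and Rong
\cite{CCR} show that negative Ricci curvature forces the existence of one point
with large injectivity radius; compare \cite[Section 2]{Rong}.

We answer both questions positively for smooth metrics whose Ricci curvature is
negative on a dense set. This is a case of an estimate for all smooth metrics,
which has one additional term measuring the local Euclidean factors. The
analytic theorem just quoted is another case. For closed $M$ we bound not only
the homology but the number of cells of a complex dominating $M$. To my
knowledge, this is new for general analytic metrics, too.

The outline of the proof comes from \cite{BGS}. The topology of the thin part
is concentrated on minimal sets of short isometries, and one has to compare the
size of these sets with the size of the thick part. In an analytic manifold the
minimal sets are complete submanifolds, and one can walk to the thick part
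through an increasing chain of them. In a smooth manifold they are merely
convex sets, and may end long before the thick part is reached. We replace the
walk by a mapping degree argument, Lemma \ref{degree}. It shows that each
relevant point is the image of a thick point under a \emph{single} nearest point
projection, taken from a bounded list. This argument was suggested by the
Knaster--Kuratowski--Mazurkiewicz lemma and by McMullen's topological method
for finding well-rounded lattices \cite{McMullen}.

The last section contains consequences for individual ends and for fundamental
groups, and examples which show the limits of the estimate.

\section{Volume versus topology}

\begin{definition}\label{notation}
Throughout, $M=\Gamma\backslash X$ is a complete connected smooth Riemannian
manifold of dimension $n\ge2$ and of finite volume, with $-1\le\sec\le0$ and
universal covering $X$. We identify $\Gamma$-invariant sets and functions on
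$X$ with sets and functions on $M$. If $M$ is not compact,
$M^+=M\cup\{\infty\}$ is its one-point compactification. Otherwise $M^+:=M$.

We write $\log_x:X\to T_xX$ for the inverse of $\exp_x$, and $\pi_D$ for the
nearest point projection onto a non-empty closed convex set $D$. For an
isometry $\gamma$ set
\[
 d_\gamma(x):=d(x,\gamma x),\qquad \abs\gamma:=\inf d_\gamma,\qquad
 \Min(\gamma):=\{d_\gamma=\abs\gamma\}.
\]
The function $d_\gamma$ is convex and $2$-Lipschitz. We call $\gamma$
\emph{semisimple} if $\Min(\gamma)\ne\emptyset$, and a group semisimple if all
its elements are. For a group $A$ put $\Min(A):=\bigcap_{a\in A}\Min(a)$.
Finally, let
\[
 \Gamma_s(x):=\langle\gamma\in\Gamma\mid d_\gamma(x)<s\rangle,\qquad
 \iota(x):=\min_{\gamma\in\Gamma-\{1\}}d_\gamma(x).
\]
Then $\Gamma_s(x)\subset\Gamma_{s+2d(x,y)}(y)$. Since the volume is finite,
$\{\iota\ge t\}\subset M$ is compact for each $t>0$.
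\end{definition}

By the Margulis lemma \cite{BGS} there are $0<\mu\le1$ and $m\ge1$, depending
only on $n$, such that each $\Gamma_\mu(x)$ has a nilpotent normal subgroup of
index at most $m$. We fix these constants.

\begin{definition}\label{split}
For semisimple $\gamma\in\Gamma-\{1\}$ let $P(\gamma)$ be the union of all
geodesics parallel to an axis of $\gamma$. This closed convex set contains
$\Min(\gamma)$, splits off a factor $\reals$, and is unchanged if $\gamma$ is
replaced by a non-trivial power.

The \emph{split locus} $E$ is the union of those $P(\gamma)$ with
$\abs\gamma<\mu$ which have non-empty interior in $X$. Let
$\nu(M)\in\{0,1,\dots,\infty\}$ be the least number of balls of radius $1$ in
$M$ which cover $E$.
\end{definition}

Recall that a space is \emph{dominated} by $L$ if its identity map factors
through $L$ up to homotopy. We can now state our result.

\begin{theorem}\label{main}
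There is a constant $C$, depending only on $n$, such that the following holds
for every $M$ as in Definition \ref{notation}.
\begin{itemize}
\item[(a)] If $\nu(M)<\infty$, then $M$ is diffeomorphic to the interior of a
compact manifold with (possibly empty) boundary.
\item[(b)] If $\nu(M)<\infty$, then $M^+$ is dominated by a CW complex with at
most $C(\vol(M)+\nu(M))$ cells.
\item[(c)] For every field $\mathbb F$,
\[
 \sum_i\dim H_i(M;\mathbb F)\le C(\vol(M)+\nu(M)).
\]
\item[(d)] Suppose that the Ricci curvature is negative definite on a dense
set, or that $M$ is real analytic and $X$ has no Euclidean de Rham factor. Then
$\nu(M)=0$. Hence $M$ is the interior of a compact manifold, and
\[
 \sum_i\dim H_i(M;\mathbb F)\le C\vol(M).
\]
\end{itemize}
\end{theorem}

Part (c) is a consequence of (b). If $M$ is orientable over $\mathbb F$, then
$H_i(M;\mathbb F)\cong H^{n-i}_c(M;\mathbb F)$, and this is a subspace of
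$H^{n-i}(M^+;\mathbb F)$. Otherwise $\mathbb F$ has characteristic different
from $2$. We then use the transfer to the orientation covering, for which
$\vol$ and $\nu$ are at most doubled.

For (d), note that the factor $\reals$ defines a parallel unit vector field on
the interior of $P(\gamma)$. The Ricci tensor vanishes on this field. If $X$ is
analytic, the field extends to a parallel field on all of $X$, which gives a
Euclidean de Rham factor.

We prove (a) and (b) in four steps. The first concerns the groups
$\Gamma_s(x)$. The second, which is the main one, bounds the size of the set of
points which lie on an invariant flat of their own group. In the third step we
locate the critical points of an exhaustion function and get (a). In the fourth
we deform $M^+$ towards the invariant flats and get (b).

We use the following standard facts \cite[II.2, II.6, II.7]{BH}. The first two
hold in every complete CAT(0) space.
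\begin{itemize}
\item[(P)] $\pi_D$ is $1$-Lipschitz. If $\gamma D=D$, then
$d_\gamma\circ\pi_D\le d_\gamma$. By successive projections it follows that, for
commuting isometries $a_1,\dots,a_j$, non-empty sets $\{d_{a_i}\le t_i\}$ have a
common point.
\item[(T)] $\abs\gamma=\lim_j d(x,\gamma^jx)/j$ for every $x$. If a positive
power of $\gamma$ is semisimple, so is $\gamma$.
\item[(F)] \emph{Flat torus theorem.} Let $A\subset\Gamma$ be generated by
commuting semisimple elements $a_1,\dots,a_j$, and let $r$ be its rank. Then
$\Min(A)=\bigcap_i\Min(a_i)$ is non-empty and splits as $\reals^r\times Y$. The
group $A$ acts as a lattice of translations on $\reals^r$ and trivially on $Y$.
Its normalizer preserves $\Min(A)$ and the splitting.
\end{itemize}

\medskip
\noindent\textbf{Step 1: Small groups.}

Call $\Delta\subset\Gamma$ \emph{small} if it is a subgroup of some
$\Gamma_\mu(x)$. A small group is finitely generated. It has a largest
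nilpotent normal subgroup $\Fit\Delta$, whose index is at most $m$. If
$\Delta\subset\Delta'$ are small, then $\Delta\cap\Fit\Delta'\subset\Fit\Delta$.
The first lemma is well known; compare \cite[\S7]{BGS}.

\begin{lemma}\label{central}
Let $N\subset\Gamma$ be finitely generated and nilpotent. Then $\abs z=0$ for
$z\in[N,N]$, and every semisimple element of $N$ is central.
\end{lemma}
\begin{proof}
For $z\in[N,N]$ the word length of $z^j$ in $N$ is $o(j)$. So $\abs z=0$ by (T).

Suppose $a\in N$ is semisimple and not central. Let $N_i$ be the first term of
the upper central series which contains an element $u$ not commuting with $a$.
Then $z:=uau^{-1}a^{-1}\in N_{i-1}$ commutes with $a$. Hence $uau^{-1}=za$ and
$a$ are commuting semisimple elements, and $z$ is semisimple by (F). As
$\abs z=0$, it has a fixed point. Thus $z=1$, a contradiction.
\end{proof}

The next lemma moves a point so that the displacements of the nilpotent
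subgroup become almost minimal, at almost no cost to the other elements. It
treats parabolic and semisimple elements at once. We use the familiar device of
passing to a limit action along a minimizing sequence.

\begin{lemma}\label{goodpoint}
Let $\Delta$ be small, $S\subset\Delta$ finite, $x\in X$ and $\delta>0$. There
is $x'\in X$ with
\[
 d_\gamma(x')<d_\gamma(x)+\delta\quad(\gamma\in S),\qquad
 d_a(x')<\abs a+\delta\quad(a\in S\cap\Fit\Delta).
\]
\end{lemma}
\begin{proof}
For a point $y$ define $\ell_y\in\reals^\Delta$ by $\ell_y(\gamma):=d_\gamma(y)$.
Let $\mathcal L$ be the closure of $\{\ell_y\mid y\in X\}$ in the product
topology. Choose weights $w_\gamma>0$ with $\sum w_\gamma\ell_x(\gamma)<\infty$,
and let $\ell$ minimize $\sum w_\gamma\ell(\gamma)$ on the compact set
$\{\ell\in\mathcal L\mid\ell\le\ell_x\}$. Then $\ell$ is a minimal element of
$\mathcal L$ for the pointwise order. It suffices to show $\ell(a)=\abs a$ for
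all $a\in N:=\Fit\Delta$.

Write $\ell=\lim\ell_{x_i}$. The group $\Delta$ acts on an ultralimit of the
pointed spaces $(X,x_i)$, which is a complete CAT(0) space with base point $o$.
Let $Y$ be the closed convex hull of $\Delta o$. We have $\ell_o=\ell$, and
$\ell_y\in\mathcal L$ for every $y\in Y$. By (P) and minimality,
\begin{equation}\label{minimal}
 \ell_{\pi_D(o)}=\ell
\end{equation}
for every non-empty closed convex $\Delta$-invariant $D\subset Y$. Moreover,
$j\abs\gamma\le\ell(\gamma^j)\le\ell_x(\gamma^j)$. So by (T) the infimum of
$d_\gamma$ on $Y$ is $\abs\gamma$.

Let $\bar N$ be the image of $N$ in the isometry group of $Y$, and suppose that
$a\in N$ has central image in $\bar N$. The $\Delta$-conjugates $a'$ of $a$ act
on $Y$ as finitely many commuting isometries. For each $t>\abs a$ the set
$D=\bigcap_{a'}\{d_{a'}\le t\}$ is therefore non-empty, and it is invariant.
Now \eqref{minimal} gives $\ell(a)\le t$. Hence $\ell(a)=\abs a$.

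It remains to see that $\bar N$ is abelian. If not, there is $a\in[N,N]$ whose
image is central and non-trivial. By the last paragraph and Lemma
\ref{central}, $\ell$ vanishes on all conjugates of $a$. So $a$ fixes
$\Delta o$, and hence $Y$, pointwise. This is a contradiction.
\end{proof}

Let $\Delta$ be small and semisimple. By Lemma \ref{central}, $\Fit\Delta$ is
abelian, say of rank $r$. Let $Q(\Delta)$ be the union of all
$\Delta$-invariant $r$-dimensional flats in $X$. In particular, $Q(1)=X$. If
$A$ is any abelian normal subgroup of finite index, it acts on each such flat
cocompactly, hence by translations. In the notation of (F) we therefore have
\begin{equation}\label{Q}
 Q(\Delta)=\reals^r\times Y^{\Delta/A}\subset\reals^r\times Y=\Min(A).
\end{equation}
The finite group $\Delta/A$ fixes the circumcenter of each of its orbits. So
$Q(\Delta)$ is non-empty, closed and convex, and $\Delta$ is the fundamental
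group of a closed flat $r$-manifold.

A closed convex subset of $X$ is a topological manifold with boundary whose
interior is totally geodesic \cite[1.6]{CGl}. Thus it has a dimension.

\begin{definition}
Set $q:=(n+1)^2$. The \emph{level} of a small semisimple group $\Delta$ of rank
$r$ is
\[
 \lev\Delta:=(n+1)r+\codim Q(\Delta)<q .
\]
A small group which is not semisimple has level $q$.
\end{definition}

\begin{lemma}\label{level}
If $\Delta\subset\Delta'$ are small, then $\lev\Delta\le\lev\Delta'$. If
$\lev\Delta=\lev\Delta'<q$, then the ranks agree and $Q(\Delta)=Q(\Delta')$.
\end{lemma}
\begin{proof}
We may assume that both groups are semisimple and have the same rank $r$. Then
$Q':=Q(\Delta')$ is contained in $Q:=Q(\Delta)$, which gives the inequality.

Suppose the dimensions agree. Then $Q'$ contains a non-empty relatively open
subset $\Omega$ of $Q$. Write $Q=\reals^r\times Y_0$ and
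$Q'=\reals^r\times Y_0'$. An element $\gamma\in\Delta'$ acts on $Q'$ as
$\gamma_0\times\mathrm{id}$. The maps $\gamma|_Q$ and
$\gamma_0\times\mathrm{id}_{Y_0}$ are isometric embeddings $Q\to X$ which agree
on $\Omega$. They send a geodesic of $Q$ starting in $\Omega$ to two geodesics
with a common initial segment. Hence they agree on $Q$. So $\gamma$ preserves
each flat $\reals^r\times\{y\}$ of $Q$, and $Q=Q'$.
\end{proof}

\medskip
\noindent\textbf{Step 2: The size of the cores.}

\begin{definition}
For $0<s\le\mu$ the \emph{core} $Z(s)$ is the set of $x\in X$ such that
$\Gamma_s(x)$ is semisimple and $x\in Q(\Gamma_s(x))$. It contains the thick
part $\{\iota\ge s\}$.

For a finitely generated semisimple abelian group $B\subset\Gamma$ set
$P(B):=\bigcap_{b\in B-\{1\}}P(b)$, with $P(1):=X$. This is a closed convex set
containing $\Min(B)$.
\end{definition}

\begin{lemma}\label{degree}
Let $A\subset\Gamma$ be finitely generated and abelian, $x\in\Min(A)-E$, and
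$0<2\epsilon\le\mu$. There are $y\in X$ and a subgroup $B\subset A$ such that
\begin{enumerate}
\item $d_a(y)\ge\epsilon$ for all $a\in A-\{1\}$;
\item $B$ is generated by elements $b$ with $d_b(y)<2\epsilon$;
\item $\pi_{P(B)}(y)=x$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $S:=\{a\in A-\{1\}\mid \abs a<2\epsilon\}$ is finite, because
$\abs a=d_a(x)$. The first condition says that $y$ lies outside the open set
\[
 U:=\bigcup_{a\in S}\{d_a<\epsilon\}.
\]
If $x\notin U$, take $y=x$ and $B=1$. So assume $x\in U$.

Let $B_t(y)$ be the group generated by $\{a\in S\mid d_a(y)<t\}$, and define
\[
 \Psi:X\to T_xX,\qquad
 \Psi(y):=\int_\epsilon^{2\epsilon}\log_x\bigl(\pi_{P(B_t(y))}(y)\bigr)\,dt .
\]
The integrand has norm at most $d(x,y)$. For given $y$ and all but finitely
many $t$, the group $B_t$ is constant near $y$. Hence $\Psi$ is continuous. It
has two further properties.

\emph{The set $\Psi(U)$ lies in a finite union of proper linear subspaces.}
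For $a\in S$ let $L_a\subset T_xX$ be the linear span of $\log_xP(a)$. Suppose
$z_1,\dots,z_n\in P(a)$ are such that the $\log_xz_i$ form a basis. The minimum
point of $d(\cdot,x)^2+\sum t_i\,d(\cdot,z_i)^2$ lies in $P(a)$ if all
$t_i\ge0$. By the implicit function theorem it depends smoothly on $(t_i)$, with
partial derivatives $\log_xz_i$ at $0$. Then $P(a)$ has interior points, which
contradicts $x\notin E$. So $L_a\ne T_xX$. If now $d_a(y)<\epsilon$, then
$P(B_t(y))\subset P(a)$ for all $t\ge\epsilon$, and hence $\Psi(y)\in L_a$.

\emph{We have $\langle\Psi(y),\log_xy\rangle>0$, unless}
\begin{equation}\label{projects}
 \pi_{P(B_t(y))}(y)=x\quad\text{for almost all }t\in(\epsilon,2\epsilon).
\end{equation}
Indeed, let $D\ni x$ be closed and convex, and suppose $z:=\pi_D(y)\ne x$. On
the segment from $x$ to $z$ the function $d(\cdot,y)^2$ is strictly convex and
has its minimum at $z$. Its derivative at $x$, which is
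$-2\langle\log_xz,\log_xy\rangle$, is therefore negative. Now integrate over
$t$.

For $R>0$ let $\Omega_R:=\{y\in U\mid d(x,y)<R\}$. Suppose that no point of
$\partial\Omega_R$ satisfies \eqref{projects}. Then the linear homotopy from
$\Psi$ to $\log_x$ has no zero on $\partial\Omega_R$. As $x\in\Omega_R$, the
Brouwer degree of $\Psi|_{\Omega_R}$ at $0$ is $1$. So $\Psi(\Omega_R)$ contains
a neighborhood of $0$, which contradicts the first property. Hence there are
$y_R\in\partial\Omega_R$ and $t_R\in(\epsilon,2\epsilon)$ with
$\pi_{P(B_{t_R}(y_R))}(y_R)=x$. If $y_R\notin U$ for some $R$, we are done.

Otherwise $d(x,y_R)=R$ for all $R$. Along a sequence $R\to\infty$, the set
$S_0:=\{a\in S\mid d_a(y_R)<t_R\}$ is constant and the segments from $x$ to
$y_R$ converge to a ray. Let $B:=\langle S_0\rangle$. The projection
$\pi_{P(B)}$ maps the segments, and hence the ray, to $x$. For $a\in S_0$ the
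convex function $d_a$ is at most $2\epsilon$ on the segments, and hence on the
ray. It is minimal at $x$, so it is constant on the ray. By (F), the ray lies in
$\Min(B)\subset P(B)$. This is a contradiction.
\end{proof}

\begin{proposition}\label{packing}
For $0<s\le\mu$, the subset $Z(s)-E$ of $M$ can be covered by at most
$C(n,s)\vol(M)$ balls of radius $1$.
\end{proposition}
\begin{proof}
Set $\epsilon:=s/2$ and $\eta:=\epsilon/m^2$. Let $x\in Z(s)-E$ and
$A:=\Fit\Gamma_s(x)$. By \eqref{Q} we have $x\in\Min(A)$. Choose $y$ and $B$ as
in Lemma \ref{degree}. We claim that $\iota(y)\ge\eta$.

Suppose $\gamma\ne1$ and $d_\gamma(y)<\eta$. Both $\gamma$ and $B$ lie in
$\Gamma_\mu(y)$. Let $N:=\Fit\Gamma_\mu(y)$ and choose $1\le i\le m$ with
$\gamma^i\in N$. Each $b\in B$ has a positive power in $N$, and this power is
central in $N$ by Lemma \ref{central}. So $\gamma^i$ preserves $P(B)$, and by
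(P)
\[
 d_{\gamma^i}(x)\le d_{\gamma^i}(y)<m\eta<s .
\]
Thus $\gamma^i\in\Gamma_s(x)$, and $\gamma^{ij}\in A$ for some $1\le j\le m$.
Since $\Gamma$ is torsion free, $\gamma^{ij}\ne1$. But
$d_{\gamma^{ij}}(y)<m^2\eta=\epsilon$, contrary to the choice of $y$. This
proves the claim.

Choose a maximal $\eta$-separated subset of $\{\iota\ge\eta\}\subset M$, and
lifts $y_1,\dots,y_l\in X$ of its points. The balls of radius $\eta/2$ around
these points are embedded in $M$ and disjoint, so $l\le C(n,s)\vol(M)$. After
translating $x$, $y$ and $B$ by an element of $\Gamma$, we have $d(y,y_i)<\eta$
for some $i$. Then
\[
 d\bigl(x,\pi_{P(B)}(y_i)\bigr)<\eta<1,
\]
and $B$ is generated by a subset of $\{\gamma\mid d_\gamma(y_i)<3\}$. The orbit
$\Gamma y_i$ is $\eta$-separated, so by volume comparison the size of this set
is bounded in terms of $n$ and $s$. For each $i$ there are thus only boundedly
many possible points $\pi_{P(B)}(y_i)$.
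\end{proof}

\medskip
\noindent\textbf{Step 3: Proof of Theorem \ref{main}(a).}

We fix scales which depend only on $n$:
\[
 s_k:=\frac{\mu}{8m}(300nm)^{k-q}\quad(0\le k\le q),\qquad
 r_k:=8nm\,s_k\quad(0\le k<q).
\]
Note that $34r_k\le s_{k+1}$. For $0\le k\le q$ let
\[
 W_k:=\{x\mid\lev\Gamma_{s_k}(x)\ge k\}.
\]
These sets are open by Lemma \ref{level}, and $W_0=X$.

For $k<q$ and $c\in Z(20r_k)$ write $\Delta_c:=\Gamma_{20r_k}(c)$, and let $F_c$
be the flat through $c$ in the decomposition \eqref{Q} of $Q(\Delta_c)$. Let
$Z_k$ be the set of those $c\in Z(20r_k)$ for which the open $r_k$-balls around
the points of $\Delta_c\,c$ cover $F_c$. Finally, for $x\in X$ put
\[
 T(x):=\{a\in\Fit\Gamma_\mu(x)\mid d_a(x)<\mu/4\}.
\]

\begin{lemma}\label{dichotomy}
Let $x\in W_k$ and $z\in X$. Suppose that $z\in\Min(a)$ for all $a\in T(x)$,
and that $d_\gamma(z)<4s_k$ whenever $d_\gamma(x)<s_k$. Then $k<q$, and there is
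a point $c$ with $d(c,z)\le4ms_k$ such that
\[
 c\in Z_k\qquad\text{or}\qquad\lev\Gamma_{20r_k}(c)>k .
\]
\end{lemma}
\begin{proof}
Let $\Delta:=\Gamma_{s_k}(x)$, with the generating set
$S:=\{\gamma\mid d_\gamma(x)<s_k\}$. The subgroup
$A:=\Delta\cap\Fit\Gamma_\mu(x)$ is normal and has index at most $m$. So its
cosets are represented by words of length less than $m$ in $S$, and it is
generated by words of length less than $2m$. These generators lie in $T(x)$.
Hence they are semisimple, and they commute by Lemma \ref{central}. By (F) and
(T), $z\in\Min(A)$ and $\Delta$ is semisimple. In particular,
$k\le\lev\Delta<q$.

Write $z=(e,y)\in\reals^r\times Y=\Min(A)$. The orbit of $y$ under $\Delta/A$,
and therefore its circumcenter, lies within $4ms_k$ of $y$. By \eqref{Q}, the
point $c:=\pi_{Q(\Delta)}(z)$ satisfies $d(c,z)\le4ms_k$. By (P),
$d_\gamma(c)<4s_k$ for $\gamma\in S$. So
$\Delta\subset\Delta':=\Gamma_{20r_k}(c)$.

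Suppose $\lev\Delta'\le k$. By Lemma \ref{level}, $\Delta'$ has rank $r$ and
$c\in Q(\Delta)=Q(\Delta')$. Thus $c\in Z(20r_k)$. The group $A$ acts on $F_c$
as a lattice generated by translations of length less than $8ms_k$. So each
point of $F_c$ is within $4nms_k<r_k$ of $Ac$, and $c\in Z_k$.
\end{proof}

As in \cite{BGS}, we build an exhaustion function from the displacements.
Choose a smooth $g:(0,\infty)\to[0,\infty)$ with $g=0$ on $[\mu,\infty)$, with
$g'<0$ on $(0,\mu)$, and with $g(t)\to\infty$ for $t\to0$. The locally finite
sum
\[
 G:=\sum_{\gamma\in\Gamma-\{1\}}g\circ d_\gamma
\]
is a smooth function on $M$. It is proper, because $G\ge g\circ\iota$.

\begin{lemma}\label{critical}
Every critical point of $G$ has distance less than $1$ from
$Z_0\cup\dots\cup Z_{q-1}$.
\end{lemma}
\begin{proof}
Let $x\in X$ be critical. Set $S:=\{\gamma\ne1\mid d_\gamma(x)<\mu\}$ and
$w_\gamma:=-g'(d_\gamma(x))>0$ for $\gamma\in S$. The convex function
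$h:=\sum_{\gamma\in S}w_\gamma d_\gamma$ has a critical point at $x$, so
$h(x)=\inf h$. On the other hand, Lemma \ref{goodpoint} gives
\[
 \inf h\le h(x)-\sum_{a\in S\cap\Fit\Gamma_\mu(x)}w_a\bigl(d_a(x)-\abs a\bigr).
\]
Hence $x\in\Min(a)$ for all $a\in T(x)$.

Let $k$ be maximal with $x\in W_k$, and apply Lemma \ref{dichotomy} with $z=x$.
We get $k<q$ and a point $c$ with $d(c,x)<r_k<1$. Since
$\Gamma_{20r_k}(c)\subset\Gamma_{s_{k+1}}(x)$, the second alternative would give
$x\in W_{k+1}$. So $c\in Z_k$.
\end{proof}

Assume now $\nu(M)<\infty$. By Proposition \ref{packing} each $Z_k$ is bounded
in $M$. So $G$ has no critical value in some interval $[G_0,\infty)$. The
normalized gradient flow identifies $\{G\ge G_0\}$ with
$\{G=G_0\}\times[0,\infty)$. This proves (a).

\medskip
\noindent\textbf{Step 4: Proof of Theorem \ref{main}(b).}

We keep the assumption $\nu(M)<\infty$ and abbreviate $v:=\vol(M)+\nu(M)$. The
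letter $C$ denotes constants which depend only on $n$. First we cover the cores
by sets whose topology is known.

\begin{lemma}\label{tubes}
For each $k<q$ there is a finite family of open subsets of $M$, called tubes,
with the following properties.
\begin{enumerate}
\item The tubes cover the open $r_k$-neighborhood of $Z_k$.
\item Each tube lies in a ball of radius $3r_k$ with center in $Z_k$.
\item Every union of tubes is homotopy equivalent to a CW complex with at most
$Cv$ cells.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $r:=r_k$. For $c\in Z_k\subset X$ let $V_c$ be the open
$2r$-neighborhood of $F_c$. It is convex, and it lies in the $3r$-neighborhood
of $\Delta_c\,c$. Choose a maximal $r$-separated subset of $Z_k\subset M$, with
lifts $c_1,\dots,c_l$. The tubes are the images of the $V_{c_i}$ in $M$. The
first two properties are clear. By Proposition \ref{packing} and the
Bishop--Gromov inequality, $l\le Cv$, and each tube meets at most $C$ others.

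Suppose $c,c'\in Z_k$ and $V_c\cap V_{c'}\ne\emptyset$. Moving $c$ by an element
of $\Delta_c$ changes neither $\Delta_c$ nor $F_c$, and similarly for $c'$. So
we may assume $d(c,c')<6r$. Since $F_c$ is connected and covered by the
$r$-balls around $\Delta_c\,c$, the group $\Delta_c$ is generated by elements
$\gamma$ with $d_\gamma(c)<2r$. They satisfy $d_\gamma(c')<14r$. Hence
$\Delta_c\subset\Delta_{c'}$, and by symmetry $\Delta_c=\Delta_{c'}$. The
distance to $F_c$ is convex and bounded on $F_{c'}$, hence constant. So the two
flats are parallel, at distance less than $4r$.

Suppose that $\gamma V_{c'}$ also meets $V_c$, where $\gamma\in\Gamma$. Then
$d(\gamma c',F_{c'})<8r$. So $d(\gamma c',\lambda c')<9r$ for some
$\lambda\in\Delta_{c'}$, and therefore $\gamma\in\Delta_{c'}$.

We have shown that $V_c$ has stabilizer $\Delta_c$, that it meets at most one
translate of each $V_{c_i}$, and that such a translate has the same stabilizer.
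A non-empty intersection of tubes is thus the quotient of a convex open set by
some $\Delta_c$. It is homotopy equivalent to the closed flat manifold
$\Delta_c\backslash F_c$. By Bieberbach's finiteness theorem, it is homotopy
equivalent to a complex with at most $C$ cells. A union of tubes is homotopy
equivalent to the homotopy colimit of the non-empty intersections of these
tubes, and there are at most $Cl$ such intersections. This gives the third
property.
\end{proof}

\begin{lemma}\label{deformation}
For each $\delta>0$ there is a continuous $\Gamma$-equivariant map $f:X\to X$
such that for all $x$
\begin{align}
 d_\gamma(f(x))&\le2d_\gamma(x)&&\text{if }d_\gamma(x)<\mu/4,\label{f1}\\
 d_a(f(x))&\le\abs a+\delta&&\text{if }a\in T(x).\label{f2}
\end{align}
It induces a map $f:M^+\to M^+$ which is homotopic to the identity.
\end{lemma}
\begin{proof}
Let $D(x)$ be the set of values for $f(x)$ allowed by \eqref{f1} and
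\eqref{f2}. It is closed and convex, and $D(\gamma x)=\gamma D(x)$.

Given $p\in X$, let $\Delta:=\Gamma_{\mu/2}(p)$ and
$S:=\{\gamma\ne1\mid d_\gamma(p)<\mu/2\}$. Lemma \ref{goodpoint} gives a point
$p'$ with $d_\gamma(p')<2d_\gamma(p)$ for $\gamma\in S$, and with
$d_a(p')<\abs a+\delta$ for $a\in S\cap\Fit\Delta$. If $x$ is close to $p$, then
$S$ contains every $\gamma\ne1$ with $d_\gamma(x)<\mu/4$, and
$\Delta\subset\Gamma_\mu(x)$. In particular $T(x)\subset\Fit\Delta$. So
$p'\in D(x)$ for all $x$ in a ball around $p$. We take this ball so small that
it embeds in $M$.

Choose a locally finite partition of unity on $M$ subordinate to the images of
these balls, and lift it to $X$. To the $\gamma$-translate of the ball around
$p$ assign the point $\gamma p'$. Let $f(x)$ be the center of mass of the
assigned points, weighted by the partition of unity at $x$. Then $f$ is
continuous and equivariant, and $f(x)\in D(x)$.

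By convexity, \eqref{f1} holds throughout the geodesic homotopy from the
identity to $f$. Where $\iota<\mu/4$, this homotopy at most doubles $\iota$. So
it extends to $M^+$, fixing $\infty$.
\end{proof}

For $\rho>0$ set $O_k:=\{\iota<2^k\rho\}\cup\{\infty\}\subset M^+$, where
$\infty$ is omitted if $M$ is compact. Fix $\rho$ so small that
$2^{q+1}\rho<\mu/4$, that $O_{q+1}$ misses the $1$-neighborhoods of the bounded
sets $Z_k$, and that $O_{q+1}$ is empty or contractible within $M^+$. The last
condition can be met by (a).

Next fix $\delta>0$ with the following property. If $\iota(y)\ge\rho$, and if
$T\subset\Gamma$ satisfies $d_a(y)\le\min\{\mu,\abs a+\delta\}$ for all
$a\in T$, then
\begin{equation}\label{near}
 \text{there is }z\in\bigcap_{a\in T}\Min(a)\text{ with }d(y,z)\le s_0 .
\end{equation}
Such a $\delta$ exists. Otherwise take counterexamples $(y_i,T_i)$ with
$\delta_i\to0$. After translating by $\Gamma$ and passing to a subsequence, the
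$y_i$ converge to a point $z$. By discreteness of $\Gamma$ we may assume that
$T_i=T$ is constant. Then $z\in\Min(a)$ for all $a\in T$, a contradiction.

The numbers $\rho$ and $\delta$ depend on $M$, but they will not enter the
estimate. Let $f$ be given by Lemma \ref{deformation}, and define open subsets
of $M^+$ by
\[
 U_k:=W_k\cup O_k\quad(k\le q),\qquad
 U_k':=\{y\mid\lev\Gamma_{22r_k}(y)>k\}\cup O_{k+1}\quad(k<q).
\]

\begin{lemma}\label{image}
We have $f(U_q)\subset O_{q+1}$. For $k<q$, the set $f(U_k)$ lies in the union
of $U_k'$ and the open $r_k$-neighborhood of $Z_k$.
\end{lemma}
\begin{proof}
Let $k\le q$ and $x\in U_k$, and suppose $y:=f(x)\notin O_{k+1}$. By \eqref{f1}
we have $x\notin O_k$, so $x\in W_k$. We work in $X$. By \eqref{f1} and
\eqref{f2} we can apply \eqref{near} to $y$ and $T(x)$. The resulting point $z$
satisfies $d_\gamma(z)<2s_k+2s_0\le4s_k$ whenever $d_\gamma(x)<s_k$. Lemma
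\ref{dichotomy} shows $k<q$, and gives a point $c$ with
$d(c,y)\le(4m+1)s_k<r_k$. If $c\notin Z_k$, then
$\lev\Gamma_{22r_k}(y)\ge\lev\Gamma_{20r_k}(c)>k$.
\end{proof}

We have no control of the topology of the sets $U_k$. Following an idea of
Gromov \cite{G81}, we measure their inclusion maps instead. For $U\subset M^+$
let $\kappa(U)$ be the least number of cells of a CW complex through which the
inclusion $U\to M^+$ factors up to homotopy. It is monotone in $U$. Since $f$
is homotopic to the identity, $f(U)\subset U'$ implies
$\kappa(U)\le\kappa(U')$. In particular,
\[
 \kappa(U_q)\le\kappa(O_{q+1})\le1 .
\]

Let $k<q$. Let $V$ be the union of the tubes of Lemma \ref{tubes}, and let $V'$
be the union of those tubes which meet $U_k'$. The tubes miss $O_{k+1}$ and have
diameter at most $6r_k$. So $\lev\Gamma_{34r_k}(y)>k$ for all $y\in V'$. Because
$34r_k\le s_{k+1}$, the open set $U'':=U_k'\cup V'$ satisfies
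\[
 U''\subset U_{k+1},\qquad V\cap U''=V',\qquad f(U_k)\subset V\cup U'' .
\]
The last inclusion is Lemma \ref{image}.

The space $V\cup U''$ is homotopy equivalent to the double mapping cylinder of
$V\leftarrow V'\to U''$. Suppose the inclusion of $U''$ is homotopic to a
composition $U''\to L\to M^+$ with $L$ a finite complex. Extend this homotopy
over the double mapping cylinder. We see that $V\cup U''\to M^+$ factors up to
homotopy through the double mapping cylinder of $V\leftarrow V'\to L$. By Lemma
\ref{tubes}, applied to $V$ and to $V'$, the latter has the homotopy type of a
complex with at most $2Cv$ cells more than $L$. Hence
\[
 \kappa(U_k)\le\kappa(U_{k+1})+2Cv .
\]
As $U_0=M^+$, we obtain $\kappa(M^+)\le1+2qCv$.

Finally, $G$ attains a minimum, so some $Z_k$ is non-empty by Lemma
\ref{critical}. Proposition \ref{packing} then gives $1\le Cv$. This absorbs the
additive constant and completes the proof of Theorem \ref{main}.

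\section{Further properties of manifolds of nonpositive curvature}

We keep the notation of Definitions \ref{notation} and \ref{split}. Part (a) of
the theorem holds for each end separately, with no assumption on the rest of
the manifold.

\begin{proposition}
If an end of $M$ has a neighborhood disjoint from $E$, then it has a
neighborhood diffeomorphic to $N\times[0,\infty)$ with $N$ closed. This applies
in particular if the Ricci curvature is negative definite near the end.
\end{proposition}
\begin{proof}
Proposition \ref{packing} and Lemma \ref{critical} do not use $\nu(M)<\infty$.
They show that, outside a compact set, all critical points of $G$ lie within
distance $1$ of $E$. So the end has a neighborhood without critical points. For
large $G_0$, the component of $\{G\ge G_0\}$ which contains the end lies in this
neighborhood. The gradient flow makes this component a product.

A convex set with interior points is the closure of its interior. So the Ricci
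tensor is degenerate at every point of $E$, which gives the last statement.
\end{proof}

For closed manifolds, domination gives more than a bound for Betti numbers. For
lattices in semisimple Lie groups, the bound on the number of generators below
is due to Gelander \cite{Gelander}.

\begin{corollary}
Let $M$ be closed, and assume one of the hypotheses of Theorem \ref{main}(d).
There is $C$, depending only on $n$, such that the following holds.
\begin{enumerate}
\item $\pi_1(M)$ has a presentation with at most $C\vol(M)$ generators and at
most $C\vol(M)$ relations.
\item $H_*(M;\mathbb Z)$ is generated by at most $C\vol(M)$ elements.
\item For each local system $\mathcal V$ of $d$-dimensional vector spaces over
any field, $\sum_i\dim H_i(M;\mathcal V)\le Cd\vol(M)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $L$ be a connected dominating complex as in Theorem \ref{main}(b). The
homology of $M$ is a direct summand of that of $L$, with the coefficients pulled
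back. This gives the last two statements.

The group $\pi_1(M)$ is isomorphic to the image of an idempotent endomorphism
$e$ of $\pi_1(L)$. The kernel of $e$ is normally generated by the elements
$x^{-1}e(x)$, where $x$ runs through a generating set. So it suffices to add one
relation for each generator to the cellular presentation of $\pi_1(L)$.
\end{proof}

For non-compact $M$ our argument dominates $M^+$ and not $M$. It therefore does
not bound the size of a presentation in that case.

\medskip\noindent
\textbf{Limits of the estimate}

Both terms in Theorem \ref{main}(c) are needed. For closed hyperbolic manifolds
of even dimension we have $\nu=0$, and the Euler characteristic is a fixed
non-zero multiple of the volume. For $n\ge3$, take the product of a $j$-sheeted
covering of a fixed closed hyperbolic surface with a very small flat
$(n-2)$-torus. Its volume can be made arbitrarily small, while both $b_1$ and
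$\nu$ are of order $j$.

The condition $\nu(M)<\infty$ cannot be dropped from Theorem \ref{main}(a).
Gromov's infinite graph manifolds \cite{G78} have $-1\le\sec\le0$, finite volume
and infinitely generated homology.

Finally, cells cannot be replaced by simplices in Theorem \ref{main}(b). Dehn
fillings of a hyperbolic knot complement give closed hyperbolic $3$-manifolds of
bounded volume with arbitrarily large torsion in $H_1$. These are not dominated
by finitely many finite complexes.

\end{document}
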